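# The $Z^{4/3}$ term in the ground state energy of heavy atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the ground state energy of a heavy neutral atom through order $Z^{4/3}$, with a remainder that is $o(Z^{4/3})$ on average over $Z$. The Thomas–Fermi, Scott and Dirac–Schwinger terms are followed by the oscillating sum of Córdoba, Fefferman and Seco, by the periodic term of Englert and Schwinger, and by a new term: the screened Coulomb energy of the shell oscillations of the density. The new term does not average out. Thus the smooth expansion has a fourth term $c_4Z^{4/3}$, with an explicit $c_4>0$. We also find the leading correction to the Thomas–Fermi density in the Coulomb norm.

## 1. Introduction

Our goal is to continue the large-$Z$ expansion of the atomic energy past the Dirac–Schwinger term. The known expansion is
$$\mathsf E(Z)=c_7Z^{7/3}+c_6Z^2+c_5Z^{5/3}+O(Z^{5/3-\delta}).\tag{1.1}$$
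Its terms were established in [LS], [Hu, SW] and [FS1] respectively. Ivrii [I1, I2] extended it to molecules and to relativistic kinetic energy. He also showed that the squared Coulomb distance between the ground state density and the Thomas–Fermi density is $O(Z^{5/3-\delta})$.

Two further terms have been proposed. Englert and Schwinger [ES, E] derived formally a periodic term of order $Z^{4/3}$. Córdoba, Fefferman and Seco [CFS] studied a sum of order $Z^{3/2}$ as the candidate for the next term. Both have mean zero in $Z$.

We prove that both terms are present, together with a nonnegative term of order $Z^{4/3}$ whose mean is positive. Its mechanism is the second order of Strutinsky's shell correction, described formally for quantum dots in [UNTB]. We know of no earlier prediction of a non-oscillating $Z^{4/3}$ term for atoms. The theorems are stated in Section 4. They concern non-relativistic neutral atoms.

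Let $\mathsf E(Z)$ be the ground state energy of
$$\sum_{j\le Z}\Bigl(-\Delta_j-\frac Z{|x_j|}\Bigr)+\sum_{i<j}\frac1{|x_i-x_j|}\qquad\text{on }\ \bigwedge^Z L^2(\mathbb R^3,\mathbb C^q).$$
Put $h=k^{-1}=Z^{-1/3}$. From now on lengths are measured in units of $h$. The Hamiltonian becomes $Z^{4/3}$ times
$$\sum_j(-h^2\Delta_j-|x_j|^{-1})+h^3\sum_{i<j}|x_i-x_j|^{-1}.$$
Let $W=|x|^{-1}-|x|^{-1}*\rho^{\rm TF}$ be the Thomas–Fermi potential, where $\rho^{\rm TF}=\frac q{6\pi^2}W^{3/2}$ has mass one. Write
$$\|f\|_{\mathsf D}^2=\iint \frac{f(x)f(y)}{|x-y|}\,dx\,dy,\qquad \kappa=\frac{q}{4\pi^2}\sqrt W .$$

The new terms are built from the classical orbits of energy zero. For $0<\mu\le\mu_0:=\max_r r\sqrt{W(r)}$ put
$$I(\mu)=\frac1\pi\int\Bigl(W-\frac{\mu^2}{r^2}\Bigr)_+^{1/2}dr,\qquad \frac1{\omega(\mu)}=\frac1{2\pi}\int\Bigl(W-\frac{\mu^2}{r^2}\Bigr)_+^{-1/2}dr,\qquad \varkappa=-I'(\mu_0).$$
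Let $\varpi_\mu$ be the radial probability measure on $\mathbb R^3$ under which $|x|$ has density $\frac\omega{2\pi}(W-\mu^2/r^2)_+^{-1/2}$. Values at $\mu_0$ are understood as limits. Further, let
$$\mathsf s(x)=\lfloor x+\tfrac12\rfloor-x,\qquad \lambda=\ell+\tfrac12,\qquad \mu_\ell=h\lambda,\qquad s_\ell=\mathsf s(kI(\mu_\ell)),\qquad s_*=\mathsf s(k\mu_0).$$
Summing over the integers $\ell\ge0$ with $\mu_\ell\le\mu_0$, define
$$\mathsf{Shell}_1=q\sum_\ell\mu_\ell\,\omega(\mu_\ell)\bigl(s_\ell^2-\tfrac1{12}\bigr)+q\mu_0\,\omega(\mu_0)\Bigl(\frac{s_*}{12}+\frac{\varkappa^2}3s_*\bigl(\tfrac14-s_*^2\bigr)\Bigr),\tag{1.2}$$
$$\xi=2q\sqrt h\sum_\ell s_\ell\,\mu_\ell\,\varpi_{\mu_\ell},\qquad \mathsf{Shell}_2=\mathcal Q(\xi):=2\pi\bigl\langle\xi,(-\Delta+4\pi\kappa)^{-1}\xi\bigr\rangle .\tag{1.3}$$

**Remark 1.1** (conventions).

(i) Let $\mathcal U$ be the real span of the functions $\exp(-(\log|x|-a)^2)$, $a\in\mathbb R$. It is dense in the radial part of $\dot H^1$, since the Mellin transform of a Gaussian in $\log r$ has no zeros. We use the potentials $U=W+h^{3/2}u$ with fixed $u\in\mathcal U$. Put $H_U=-h^2\Delta-U$ and $P_U=1_{(-\infty,0)}(H_U)$. Constants may depend on $q$ and $u$, and $c>0$ denotes small constants.

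(ii) The *layer* $b$ is $\{|x|\asymp b\}$, and sums over $b$ are dyadic. In *local units*, $b$ for length and $W(b)$ for energy, $H_U$ becomes $-\hbar^2\Delta-V$. Here $V\asymp1$ has bounded derivatives, and $\hbar=h/(b\sqrt{W(b)})$.

(iii) The *semiclassical zone* is $\mathcal X=\{h^{1.8}\le|x|\le h^{-0.9}\}$. There $h\lesssim\hbar\lesssim h^{0.1}$. We fix $M=h^{-1/1000}$.

## 2. Functional analytic arguments

Write $H=H_W$, $P=P_W$ and $P^\perp=1-P$. For $0\le\gamma\le1$ with density $\rho_\gamma$ put
$$\mathsf T(\gamma)=\operatorname{Tr}H(\gamma-P)\ge0,\qquad \eta_\gamma=h^{3/2}(\rho_\gamma-h^{-3}\rho^{\rm TF}),\qquad \mathsf X(\gamma)=\iint\frac{\operatorname{tr}|\gamma(x,y)|^2}{|x-y|}dx\,dy,$$
$$\mathsf{Dirac}=-\frac q{8\pi^3h}\int W^2,\qquad \mathcal E_0=\operatorname{Tr}HP-\tfrac12h^{-3}\|\rho^{\rm TF}\|_{\mathsf D}^2+\mathsf{Dirac}.$$
Completing the square gives
$$\operatorname{Tr}(-h^2\Delta-|x|^{-1})\gamma+\tfrac12h^3\|\rho_\gamma\|_{\mathsf D}^2+\mathsf{Dirac}=\mathcal E_0+\mathsf T(\gamma)+\tfrac12\|\eta_\gamma\|_{\mathsf D}^2.\tag{2.1}$$
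We need the following one-particle facts, which are proved in Section 3.

**Proposition 2.1.**

(i) The density of $P_U$ is $\lesssim h^{-3}W^{3/2}+(1+|x|)^{-3}$, and that of $1_{(-\infty,1]}(H)$ is $\lesssim h^{-3}(1+W^{3/2})$. Both are $\lesssim h^{-6}$.

(ii) In $\mathcal X$, in local units, $\rho_{P_U}=\frac q{6\pi^2}\hbar^{-3}V^{3/2}+O(M\hbar^{-2})$. The spectral projector for $[-2M\hbar,2M\hbar]$ has density $O(M\hbar^{-2})$.

(iii) In $\mathcal X$, in local units,
$$\Gamma(x,r):=\int|P(x,y)|^2\min\Bigl(1,\frac{|x-y|}r\Bigr)dy\lesssim\frac{\hbar^{-2}|\log h|}{\min(r,\sqrt\hbar)} .$$

(iv) $\operatorname{Tr}P_U=Z+O(h^{-5/3})$, and $H$ has $O(h^{-15/8})$ eigenvalues in $[-h^{3/2},0)$.

(v) $-\frac12h^3\mathsf X(P_U)=\mathsf{Dirac}+O(h^c)$. The set $|x|\ge b\ge1$ contributes $O(h^{-1}b^{-5}+h^3)$ to $h^3\mathsf X(P_U)$.

### 2.1. Estimate from below

The correlation estimates of Bach [B] and Graf–Solovej [GS] give an error $Z^{5/3-\delta}$. We use their decomposition into balls, and sharpen it with particle–hole pair operators as in [HPR].

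**Proposition 2.2.** If $\gamma$ is the one-particle density matrix of a ground state $\Psi$, then
$$Z^{-4/3}\mathsf E(Z)\ge\mathcal E_0+(1-Ch^c)\mathsf T(\gamma)+\tfrac12\|\eta_\gamma\|_{\mathsf D}^2-Ch^c .$$

*Proof.* (a) *Excitations.* Let $\gamma^{\rm ex}=P^\perp\gamma P^\perp+P(1-\gamma)P$, with density $n$. Then $\mathsf T:=\mathsf T(\gamma)=\operatorname{Tr}|H|\gamma^{\rm ex}$. By Proposition 2.1(iv),
$$\mathcal N:=\int n=2\operatorname{Tr}P(1-\gamma)+Z-\operatorname{Tr}P\lesssim h^{-15/8}(1+\mathsf T).$$
The Lieb–Thirring inequality gives $\|\rho_\gamma\|_{5/3}+\|n\|_{5/3}\lesssim h^{-3}$.

For a layer $b$ in $\mathcal X$, let $n_{\rm lo}$ and $n_{\rm hi}$ be the densities of $\gamma^{\rm ex}$ compressed to $|H|\le M\hbar W(b)$ and to $|H|>M\hbar W(b)$. Then $n\le2n_{\rm lo}+2n_{\rm hi}$. Put
$$\theta_b=\int_{|x|\asymp b}(\hbar n_{\rm hi}+M\hbar^2n_{\rm lo}),\qquad e_b=h^3b^{-1}\hbar^{-3}=b^2W(b)^{3/2}\lesssim1 .$$
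We have $\int n_{\rm hi}\le\mathsf T/(M\hbar W(b))$. The integral of $n_{\rm lo}$ over the layer is at most $\min(CM\hbar^{-2},\mathcal N)$. Since $e_b\lesssim W(b)$ and $e_b\hbar\le h$,
$$e_b\theta_b\lesssim M^{-1}\mathsf T+M^{3/2}h\mathcal N^{1/2}\lesssim M^{-1}(1+\mathsf T).\tag{2.2}$$

We also claim that
$$h^3\int n^{4/3}\lesssim h^c(1+\mathsf T).\tag{2.3}$$
On $|x|\le h^{1.8}$ this follows from Hölder's inequality. Elsewhere $n\lesssim h^{-3}(1+W^{3/2})+n_1$, where $n_1$ is the density of the compression to $H>1$, so that $\int n_1\le\mathsf T$. The set where $n_1$ dominates contributes $\lesssim h^3\mathsf T^{1/2}\|n\|_{5/3}^{5/6}\lesssim(h\mathsf T)^{1/2}$. The rest contributes $\lesssim h^2\int(1+\sqrt W)n\lesssim h^2\mathcal N+\sum_be_b\theta_b$. This proves (2.3).

(b) *One ball.* Let $\chi$ be the indicator of the ball with centre $z$ and radius $r$. Put
$$\alpha=P\chi P,\quad\beta=P^\perp\chi P^\perp,\quad N_0=\operatorname{Tr}\alpha,\quad S=N_0-\operatorname{Tr}\alpha^2,\quad N_1=\operatorname{Tr}\chi\gamma,\quad m=\textstyle\int\chi n,$$
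$$\delta(z,r)=\operatorname{Var}_\Psi d\Gamma(\chi)-N_1+\operatorname{Tr}\alpha^2 ,$$
where $d\Gamma$ denotes second quantization. By (A.1),
$$\Bigl\langle\sum_{i<j}|x_i-x_j|^{-1}\Bigr\rangle=\tfrac12\|\rho_\gamma\|_{\mathsf D}^2-\tfrac12\mathsf X(P)+\frac1{2\pi}\iint\delta(z,r)\frac{dz\,dr}{r^5}.\tag{2.4}$$
The variance is nonnegative and $d\Gamma(\chi)$ is integer-valued. Hence
$$\delta\ge-S-|N_1-N_0|,\qquad \delta\ge-\min(N_1,N_1^2).\tag{2.5}$$

For a finer bound write $d\Gamma(\chi)=N_0+\mathbf b+\mathbf b^*+\mathbf d_p-\mathbf d_h$, where
$$\mathbf b=d\Gamma(P\chi P^\perp),\qquad \mathbf d_p=d\Gamma(\beta),\qquad \mathbf d_h=N_0-d\Gamma(\alpha).$$
Let $\mathbf d$ be $\mathbf d_p-\mathbf d_h$ minus its expectation, and let $m_2=\operatorname{Tr}\gamma\beta^2+\operatorname{Tr}(1-\gamma)\alpha^2\le m$. Expand the variance, commute $\mathbf b$ to the right, and use $\chi^2=\chi$. This gives
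$$\begin{aligned}\delta={}&-2\operatorname{Tr}(\gamma-P)\chi P\chi+\bigl(\|\mathbf d\Psi\|^2-m_2\bigr)+4\operatorname{Re}\langle\mathbf d\Psi,\mathbf b\Psi\rangle\\&+2\|\mathbf b\Psi\|^2+2\operatorname{Re}\langle\mathbf b^*\Psi,\mathbf b\Psi\rangle-4(\operatorname{Re}\langle\mathbf b\rangle)^2 .\end{aligned}\tag{2.6}$$
Put $B=\|\mathbf b\Psi\|$. Since $\|\mathbf b^*\Psi\|^2\le B^2+S$, the second line is at least $-2B\sqrt S-4B^2$.

The operators $\mathbf d_p\ge0$ and $0\le\mathbf d_h\le N_0$ commute, and $\langle\mathbf d_p^2+\mathbf d_h^2\rangle\ge m_2$. Hence $\|\mathbf d\Psi\|^2\ge m_2-e$ with $e=\min(m,2N_0m+m^2)$. The second and third terms of (2.6) together are therefore at least $-e-4\sqrt mB-4B^2$.

Let $\Pi_1\le P$ and $\Pi_2\le P^\perp$ be spectral projectors. With an orthonormal basis $(\phi_j)$ of $\operatorname{Ran}\chi$ we have $d\Gamma(\Pi_1\chi\Pi_2)=\sum_j a^*(\Pi_1\phi_j)a(\Pi_2\phi_j)$, and the two factors anticommute. By Cauchy–Schwarz, for $\{i,j\}=\{1,2\}$ in either order,
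$$\|d\Gamma(\Pi_1\chi\Pi_2)\Psi\|^2,\ \ \|\chi\Pi_1\gamma\Pi_2\chi\|_1^2\ \le\ \operatorname{Tr}(\chi\Pi_i)\operatorname{Tr}(\chi\Pi_j\gamma^{\rm ex}\Pi_j).$$
In particular $B^2\le N_0m$.

For $z\in\mathcal X$ and $r\le|z|/4$, split $P$ and $P^\perp$ into their low and high parts. Choose $j$ to be a high part whenever there is one. In local units this gives
$$B^2+\|\chi P\gamma P^\perp\chi\|_1^2\lesssim\mathcal B^2:=(r/\hbar)^3\int\chi(n_{\rm hi}+M\hbar n_{\rm lo}).\tag{2.7}$$
The first term of (2.6) is thus $O(\min(1,N_0)(m+\mathcal B))$. Altogether
$$-\delta\lesssim\mathcal B^2+\mathcal B\bigl(\sqrt S+\min(1,N_0)\bigr)+m\min(1,\sqrt{N_0})+\min(m,m^2).\tag{2.8}$$

(c) *Integration.* Let $r_1(z)=\frac14|z|\min(1,M^{1/4}\hbar^{1/2})$.

For $z\in\mathcal X$ and $r\le r_1$ we use (2.8). Integrating in $z$ over a layer, in local units,
$$\int\mathcal B^2\lesssim r^6\hbar^{-4}\theta_b,\qquad \int m\lesssim r^3\hbar^{-2}\theta_b,$$
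$$\int\bigl(S+\min(1,N_0)^2\bigr)\lesssim M^{1/4}|\log h|\,(r/\hbar)^2\min(1,r/\hbar).$$
The last bound uses $S\le N_0\lesssim(r/\hbar)^3$ and Proposition 2.1(iii). So the first three terms of (2.8) contribute to $h^3\iint r^{-5}\delta$ at most
$$Ce_b|\log h|^2\bigl(M^{1/2}\theta_b+M^{1/8}\theta_b^{1/2}\bigr).$$
The $r$-integral of the last term is bounded by the $4/3$ power of the maximal function of $n$. This is controlled by (2.3).

For $z\notin\mathcal X$ and $r\le r_1$ we use the second bound in (2.5) and the maximal inequality. The error is $Ch^3\int\rho_\gamma^{4/3}$ over $\{|x|\le2h^{1.8}\}\cup\{|x|\ge h^{-0.9}/2\}$. On the first set use Hölder's inequality. On the second use $\rho_\gamma\le2\rho_P+2n$ and (2.3).

For $r\ge r_1(z)$ we use the first bound in (2.5). Every point $x$ of such a ball has $r_1(x)\lesssim r$, so the error is at most
$$Ch^3\int r_1(x)^{-1}\bigl(\Gamma(x,r_1(x))+|\rho_\gamma-\rho_P|\bigr)dx .$$
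Outside $\mathcal X$ this is $O(h^{0.3})$, by $\Gamma\le\rho_P$, $r_1\gtrsim h^{0.05}|x|$ and Hölder's inequality. On a layer in $\mathcal X$, (2.7) with $r\to0$ gives $\int|\rho_\gamma-\rho_P|\lesssim\hbar^{-2}(\theta_b+\theta_b^{1/2})$. The layer therefore contributes $\lesssim e_b(M^{-1/4}|\log h|+\theta_b+\theta_b^{1/2})$.

By (2.2), the sum of all errors over the $O(|\log h|)$ layers is $O(h^c(1+\mathsf T))$. We conclude with (2.1), (2.4) and Proposition 2.1(v). ∎

### 2.2. Estimate from above

**Proposition 2.3.** For every $u\in\mathcal U$,
$$Z^{-4/3}\mathsf E(Z)\le\mathcal E_0+\mathsf T(P_U)+(\tfrac12+Ch^c)\|\eta_{P_U}\|_{\mathsf D}^2+Ch^c.$$

*Proof.* Let $\vartheta^2+\tilde\vartheta^2=1$ be a smooth partition, with $\vartheta=1$ on $|x|\le b$ and $\vartheta=0$ on $|x|\ge2b$. Take $b=\epsilon h^{-4/9}$ and $\gamma=\vartheta P_U\vartheta$. The cutoff removes a charge $\gtrsim(hb)^{-3}$, so $\operatorname{Tr}\gamma\le Z$ if $\epsilon$ is small. Hence Lieb's variational principle applies to $\gamma$.

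Apply the IMS formula, and the Lieb–Thirring inequality to $\tilde\vartheta P_U\tilde\vartheta$. They show that the cutoff raises $\mathsf T$ by at most $Ch^{-3}b^{-7}\lesssim h^{1/9}$. The cutoff changes $\eta$ by $O(h^{-3/2}b^{-7/2})=O(h^{1/18})$ in norm, and $h^3\mathsf X$ by $O(h)$. Now use (2.1). ∎

## 3. Semiclassical methods

We use Langer's variable $t=\log r$. Primes on functions of $t$ denote $d/dt$.

**The potential.** Let $\Lambda=r^2W$, $y=1-\Lambda'/\Lambda$ and $z=\frac{2q}{3\pi}r\sqrt\Lambda$. The Thomas–Fermi equation reads
$$y'=y+y^2-z,\qquad z'=z(3-y)/2 .$$
The trajectory runs from $(0,0)$ to the saddle $(3,12)$, whose stable exponent is $\sigma=(\sqrt{73}-7)/2\approx0.77$. It is a bounded trajectory of a polynomial field, so it extends holomorphically to a strip about the real axis. In this strip
$$\Lambda=r-B_0r^2+O(r^{5/2})\quad(r\to0),\qquad \Lambda=B_1r^{-2}\bigl(1+B_2r^{-\sigma}+O(r^{-2\sigma})\bigr)\quad(r\to\infty),\tag{3.1}$$
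with $B_2\ne0$.

From $y''=(1+2y)y'-z(3-y)/2$ we see that the regions $\{y\ge3,\ y'\ge0\}$ and $\{y\le3,\ y'\le0\}$ are forward invariant. A nonconstant trajectory in either region cannot reach the saddle. Hence $0<y<3$ and $y'>0$.

For small $h$, (3.1) and $y'>0$ also hold uniformly for $r^2U$. We write $\Lambda$ for this function too.

**Classical integrals.** For $E\le0$ put
$$Q=\Lambda+Er^2-\mu^2,\qquad D=\Lambda+|E|r^2+\mu^2,$$
and assume $\max Q\ge0$. The function $L=\log((\mu^2+|E|r^2)/\Lambda)$ has bounded derivatives in a strip. With $\tau=|E|r^2/(\mu^2+|E|r^2)$ we have $L'=y-1+2\tau$ and $L''=y'+4\tau(1-\tau)$. So $L$ is convex and $L''+|L'|\ge c$.

Therefore, in a fixed narrower strip, $Q$ has exactly two zeros $t_-\le t_+$, and
$$|Q|\asymp D\prod_\pm\min(1,|t-t_\pm|).$$
Put
$$R=e^{t_+},\qquad \underline R=\min(R,1),\qquad\overline R=\max(R,1),\qquad w=\min(1,t_+-t_-).$$
From $Q(t_\pm)=0$ and the signs of $Q'(t_\pm)$,
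$$e^{t_-}\asymp\mu^2,\qquad R\asymp\min(|E|^{-1},|E|^{-1/4},\mu^{-1}).\tag{3.2}$$

Let $[\,\cdot\,]$ denote $\frac1{2\pi}\oint\cdot\,dt$ along a contour at a fixed small distance from $[t_-,t_+]$. We orient it so that $[aQ^{-1/2}]=\frac1\pi\int_{t_-}^{t_+}aQ^{-1/2}dt$, and use the latter formula when $a$ is not analytic. Define
$$I(E,\mu)=[Q^{1/2}],\qquad T=\partial_EI=\tfrac12[r^2Q^{-1/2}],\qquad I_2=-\tfrac1{48}[Q''Q^{-3/2}].$$
On the contour $|Q|\asymp D\asymp\Lambda$. We claim that
$$T\asymp\underline R^{3/2}\overline R^3,\qquad|I_2|\lesssim R,\qquad I=\tfrac12(B_0-E)^{-1/2}-\mu+O(R^2)\ \text{ for small }R.\tag{3.3}$$
The first bound is immediate. For $\Lambda=r-B_0r^2$, residues give the stated main term of $I$ and $I_2=0$. By (3.1), passing to the true $\Lambda$ changes the integrands by a factor $1+O(r^{3/2})$. This proves the remaining bounds for small $R$. For $R\gtrsim1$ and small $\mu$, integrate the bound $|\partial_EI_2|\lesssim R^5$. For $\mu\gtrsim1$, estimate $I_2$ directly.

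These bounds persist under complex changes of $E$ by $cU(R)$ and of $\mu$ by $c\mu$. Let $E=\mathcal H(\nu,\mu)$ be the inverse of $\nu=I(E,\mu)$, and put
$$\mathcal H_2=-I_2/T,\qquad \tilde{\mathcal H}=\mathcal H+\tfrac14(\nu+\mu)^{-2},\qquad \Sigma=\underline R^{1/2}/\overline R .$$
Then $\underline R\asymp(\nu+\mu)^2$, and Cauchy's estimates give
$$|\partial_\nu^{j+1}\mathcal H|\lesssim T^{-1}\Sigma^{-j},\qquad|\partial_\nu^j\mathcal H_2|\lesssim RT^{-1}\Sigma^{-j},\qquad|\partial_\nu^{j+1}\tilde{\mathcal H}|\lesssim(\nu+\mu)^{-j}\ \ (j\le3).\tag{3.4}$$

For $U=W$ and $E=0$, take $\Lambda$ as the variable of integration on each of its two monotone branches. By (3.1), $-I'(\mu)=\frac32+B_3\mu^\sigma+O(\mu)$ in a narrow sector, with $B_3\ne0$. Together with Theorem A.1 this gives
$$-I''\asymp\mu^{\sigma-1},\qquad|I^{(j)}|\lesssim\mu^{1+\sigma-j}\ \ (j\ge2),\qquad J:=I-\mu I'\asymp1 .\tag{3.5}$$
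Note that $J=\partial_k\bigl(kI(\lambda/k)\bigr)$.

Let $\mathsf b$ be $1$-periodic with mean zero and total variation $O(1)$. By Theorem A.3(i) and partial summation,
$$\Bigl|\sum_\ell g(\mu_\ell)\,\mathsf b(kI(\mu_\ell))\Bigr|\lesssim k^{2/3}\|g\|_{BV},\qquad\#\{\ell:\operatorname{dist}(kI(\mu_\ell),\mathbb Z+\tfrac12)\le\epsilon\}\lesssim\epsilon k+k^{2/3}.\tag{3.6}$$
Here $\|g\|_{BV}$ is the supremum plus the total variation.

### 3.1. Eigenvalues

We need the second order Bohr–Sommerfeld rule with an error that is uniform down to the $1s$ state. We prove it in the manner of Ehrenfest's adiabatic principle, by following each eigenvalue to the hydrogenic limit. In this subsection $U$ is frozen and $h=1/k$ is a free parameter.

An eigenfunction has the form $r^{-1/2}\psi(t)Y_{\ell m}$, where $h^2\psi''+Q\psi=0$ and $\mu=h\lambda$. Write $\langle a\rangle=\int a\psi^2dt$, normalized by $\langle r^2\rangle=1$. Integration by parts gives the hypervirial identity
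$$\langle\mathcal Lg+h^2g'''\rangle=0,\qquad\mathcal Lg:=4Qg'+2Q'g .\tag{3.7}$$

We have $Q=r-\mu^2+O(r^2/\underline R)$, and this may be differentiated. So $g=1$ gives $\langle r\rangle\lesssim1/\underline R$. For $g=(r+b)^{-1/2}$,
$$\mathcal Lg=2(b+\mu^2)r(r+b)^{-3/2}+O(r^{3/2}/\underline R),\qquad|g'''|\le\tfrac12r(r+b)^{-3/2}.$$
Since $h^2\le4\mu^2$, we obtain
$$\langle r\rangle\lesssim\underline R^{-1},\qquad\langle1_{r\asymp b}\rangle\lesssim b^{-1/2}\underline R^{-3/2}.\tag{3.8}$$
For $r\le\mu^2/4$ we have $Q\le-\mu^2/2$. There $\psi'/\psi\ge\lambda/\sqrt2$, so $\psi$ decays geometrically to the left.

If $[aQ^{-1/2}]=0$, the equation $\mathcal Lg=a$ has the solution $g=\frac14Q^{-1/2}\int_{t_\pm}^taQ^{-1/2}$. It is regular at both turning points. Let a star denote the supremum over a unit neighbourhood. For real $a$, holomorphic in a strip, we have in a narrower strip
$$|g|\lesssim D^{-1}|a|^*+\mathcal I,\qquad \mathcal I:=D^{-1/2}\min_\pm\Bigl|\int_{t_\pm}^t|a|^*D^{-1/2}\Bigr| .\tag{3.9}$$
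Away from $t_\pm$ this is read off from the formula; when $w$ is small, use that $a$ has a zero in $[t_-,t_+]$. Near $t_\pm$ it follows from the maximum principle.

For $a\in C^3$ we have instead
$$|g'''|\lesssim D^{-1}\sum_{j\le3}w^{j-4}|a^{(j)}|^*+w^{-4}\mathcal I .\tag{3.10}$$
To see this within $w/2$ of $t_-$, put $p=Q/(t-t_-)\asymp wD$ and differentiate
$$g=\tfrac14p^{-1/2}\int_0^1(ap^{-1/2})(t_-+v(t-t_-))\,v^{-1/2}dv .$$
The point $t_+$ is treated in the same way. Elsewhere differentiate the equation $\mathcal Lg=a$.

**Proposition 3.1.** The negative eigenvalues $E_n$, $n=0,1,\dots$, with angular momentum $\ell$ satisfy
$$\bigl|kI(E_n,\mu)+hI_2(E_n,\mu)-n-\tfrac12\bigr|\lesssim h^2\lambda^{-1}\underline R^{1/2}\overline R^3 .\tag{3.11}$$

*Proof.* Let $\Phi=kI+hI_2$, and put
$$y_0=Q^{-1/2},\qquad y_1=\tfrac18Q''Q^{-5/2}-\tfrac5{32}Q'^2Q^{-7/2},\qquad Y=y_0+h^2y_1 .$$
Direct computation gives $\mathcal Ly_0=0$ and $\mathcal Ly_1=-y_0'''$. The quantity $\Phi$ is a translation invariant functional of $\tilde Q=k^2Q$, with variation $\frac h2[Y\delta\tilde Q]$.

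Increase $k$ with $n$ and $\ell$ fixed. Then
$$k\partial_k\tilde Q-2\tilde Q'=-2k^2a,\qquad a=r^2\bigl(\partial_r(rU)-{\rm const}\bigr).$$
Hence $k\,d\Phi/dk=-k[aY]$. The Hellmann–Feynman formula and $\langle Q'\rangle=0$ give $\langle a\rangle=0$.

Solve $a=\alpha_0r^2+\mathcal Lg_0$ and $-g_0'''=\alpha_1r^2+\mathcal Lg_1$, with the constants fixed by the solvability condition. By (3.1),
$$|a-\alpha_0r^2|\lesssim r^2(\min(r,1)+R)^{1/2}\quad(R\le1),\qquad |a-\alpha_0r^2|\lesssim\min(r^2,r^{-2})+r^2R^{-3}\quad(R\ge1).$$
So (3.9) gives, successively,
$$|g_0|\lesssim\underline R^{1/2}\Bigl(\mu^2+r+\frac{r^2}R\Bigr),\qquad|\alpha_1|\lesssim\frac{\underline R^{1/2}}R,\qquad|g_1|\lesssim\underline R^{1/2}\Bigl(1+\log_+\frac{\mu^2}r\Bigr)+Rr^2 .$$
The derivatives of $g_0$ and $g_1$ obey the same bounds.

With $\alpha=\alpha_0+h^2\alpha_1$,
$$a=\alpha r^2+(\mathcal L+h^2\partial_t^3)(g_0+h^2g_1)-h^4g_1''' .$$
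By (3.7), (3.8) and $R\lesssim1/\mu$, we get $|\alpha|=h^4|\langle g_1'''\rangle|\lesssim h^4/(\mu\underline R)$. Integrating by parts on the contour,
$$[aY]=\alpha[r^2Y]+h^4[y_1g_0'''-y_0g_1''']=O\bigl(h^4T/(\mu\underline R)\bigr).$$
Thus $|k\,d\Phi/dk|$ is bounded by the right-hand side of (3.11).

Since $U-1/r$ is bounded, $E_n(k')=-k'^2/(4(n+\ell+1)^2)+O(1)$. By (3.3), $\Phi\to n+\frac12$ as $k'\to\infty$.

It remains to check that $R(k')\lesssim R(k)$ for $k'\ge k$. For $k'\le Ck$ this follows from (3.2), because $|E_n|$ increases with $k'$. For $k'\ge Ck$ we have $|E_n|\ge1$, because $n+\ell\lesssim k$ by Theorem A.4(iv), and (3.2) applies again. Integration from $k$ to $\infty$ proves (3.11). ∎

Put $\nu_n=h(n+\frac12)$. Call a state *good* if $R\le C_0h^{-0.6}$, where $C_0$ is large. Other states have $\mu<h^{0.6}$ and $|E|<h^{2.4}$. For good states, (3.11) and (3.4) give
$$I(E_n,\mu)=\nu_n+O(h/\lambda),\qquad E_n=(\mathcal H+h^2\mathcal H_2)(\nu_n,\mu)+O\bigl(h^4\mu^{-1}(\nu_n+\mu)^{-2}\bigr).\tag{3.12}$$

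**Corollary 3.2.** The number of negative eigenvalues of the radial operator with angular momentum $\ell$ is
$$N_\ell=\bigl\lfloor kI(0,\mu)+\tfrac12+O(\lambda^{-1}+k\lambda^{-4})\bigr\rfloor .\tag{3.13}$$
Moreover, Proposition 2.1(iv) holds.

*Proof.* Let $k_n$ be the value of $k$ at which $E_n$ emerges from $0$. There (3.11) gives
$$|k_nI(0,\lambda/k_n)-n-\tfrac12|\le C(\lambda^{-1}+k_n\lambda^{-4}).$$
For large $\lambda$, both functions $kI(0,\lambda/k)\pm Ck\lambda^{-4}$ increase with $k$. This proves (3.13) for large $\lambda$. For bounded $\lambda$ it says only that $N_\ell\lesssim k$.

Passing from $W$ to $U$ changes $kI$ by $O(k^{-1/2})$. Also $2q\sum_\ell\lambda kI(\mu_\ell)=Z+O(k)$. So (3.6) gives the formula for $\operatorname{Tr}P_U$.

For $\mu\ge h^{0.1}$, an eigenvalue in $[-h^{3/2},0)$ forces $kI(\mu)$ to lie within $Ch^{1/2}\mu^{-3}\le Ch^{0.2}$ of $\mathbb Z+\frac12$. These channels contribute $O(k^{1.8})$ eigenvalues, by (3.6). For $h^{0.6}\le\mu\le h^{0.1}$ there are $\lesssim1+k\min(h^{3/2}\mu^{-3},h^{3/8})$ such levels per channel, contributing $O(k^{15/8})$. The channels $\mu<h^{0.6}$ contain only $O(k^{1.8})$ states in all. ∎

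### 3.2. Trace term

**Proposition 3.3.** There are constants $a_j$ such that
$$\operatorname{Tr}HP=a_3h^{-3}+a_2h^{-2}+a_1h^{-1}+\mathsf{Shell}_1+O(h^{1/3}).$$

*Proof.* (a) We first show that
$$q^{-1}\operatorname{Tr}HP=\sum_\ell2\lambda\sum_{\nu_n\le I(\mu_\ell)}(\mathcal H+h^2\mathcal H_2)(\nu_n,\mu_\ell)+O(h^{1/3}).\tag{3.14}$$
The errors in (3.12) sum to $O(h|\log h|)$.

For $\mu\ge h^{0.6}$, the range of $n$ in (3.14) differs from the true range only if $kI(\mu)$ is within $O(1/\lambda)$ of $\mathbb Z+\frac12$. This happens in $O(k^{2/3})$ channels, and each contributes $O(h)$.

For $\mu<h^{0.6}$, compare with the first channel above $h^{0.6}$, using that eigenvalues increase with $\ell$. This shows that the states with $\nu_n\le I(\mu)-Ch^{0.6}$ exist and are good. All other terms, on either side of (3.14), are $O(h^{2.4})$. They total $O(h^{0.6})$.

(b) With $s=\mathsf s(I/h)$ and $\mathsf b_3(s)=s^3/6-s/24$, the Euler–Maclaurin formula reads
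$$\begin{aligned}\sum_{\nu_n\le I}f(\nu_n)={}&\frac1h\int_0^If+\frac h{24}f'(0)+sf(I)+h\Bigl(\frac{s^2}2-\frac1{24}\Bigr)f'(I)\\&+h^2\mathsf b_3(s)f''(I)+O(h^3\|f'''\|_{BV}).\end{aligned}\tag{3.15}$$
Apply it to $\tilde{\mathcal H}$, and apply its version with remainder $O(h\|f'\|_{BV})$ to $\mathcal H_2$. For the function $-\frac14(\nu+\mu)^{-2}$, the correction at $\nu=0$ is exactly $-d_\ell/(4h^2)$, where
$$d_\ell=\sum_{N>\ell}N^{-2}-\lambda^{-1}=-\tfrac1{12}\lambda^{-3}+O(\lambda^{-5}).$$

By (3.4), the remainders are $O(h^3\mu^{-2})$. They total $O(h|\log h|)$. The boundary terms $h^2s_\ell\mathcal H_2$ and $h^2\mathsf b_3(s_\ell)\partial_\nu^2\mathcal H$ total $O(h^{1/3})$, by (3.6). At $\nu=I(\mu)$ we have $\mathcal H=0$ and $\partial_\nu\mathcal H=\omega$. So what is left of (3.14) is
$$\sum_\ell\Bigl(2h^{-2}\mu F_0(\mu)+2\mu F_2(\mu)-\frac{\lambda d_\ell}{2h^2}+\mu\,\omega(\mu)\bigl(s_\ell^2-\tfrac1{12}\bigr)\Bigr)_{\mu=\mu_\ell},\tag{3.16}$$
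$$F_0=\int_0^I\mathcal H\,d\nu=-\frac2{3\pi}\int(\Lambda-\mu^2)_+^{3/2}\frac{dt}{r^2},\qquad F_2=\int_0^I\mathcal H_2\,d\nu+\frac1{24}\partial_\nu\tilde{\mathcal H}(0,\mu).$$

(c) We sum over $\ell$, again by (3.15). On the inner branch, $r^{-2}dt=(\Lambda^{-3}+{\rm const}\,\Lambda^{-2}+O(\Lambda^{-3/2}))\,d\Lambda$. Differentiate $F_0$ twice in $\mu^2$, insert this expansion, and integrate back. This shows that $\mu F_0$ is a quadratic polynomial plus a function whose $j$-th derivative is $O(\mu^{3-j}(1+|\log\mu|))$.

At $\mu_0$ we have $F_0=F_0'=0$ and $F_0''=-\omega(\mu_0)\varkappa^2$. So, modulo constant multiples of $h^{-3}$ and $h^{-1}$ and an error $O(h\log^2h)$, the first term of (3.16) gives
$$\tfrac13\mu_0\,\omega(\mu_0)\varkappa^2s_*\bigl(\tfrac14-s_*^2\bigr).$$

By (3.4) and Cauchy's estimates in $\mu$, $|F_2^{(j)}|\lesssim\mu^{-j}(1+|\log\mu|)$. In the same sense, the second term gives
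$$2\mu_0F_2(\mu_0)s_*=\tfrac1{12}\mu_0\,\omega(\mu_0)s_*-\frac{s_*}{24\mu_0^2}.$$
The third term gives
$${\rm const}\cdot h^{-2}-\frac1{24h^2(k\mu_0+s_*)}+O(h).$$
Its part of order one is $s_*/(24\mu_0^2)$. Adding up, we obtain (1.2). ∎

### 3.3. N- and D-terms

In this subsection and the next, kernels are written without spin. Let $f_0$ be smooth, with $f_0'$ compactly supported and $f_0=0$ near $+\infty$. In local units put $f=f_0(\cdot/\epsilon)$ with $\epsilon=M\hbar$, and
$$f^w(x,y)=(2\pi\hbar)^{-3}\int e^{ip\cdot(x-y)/\hbar}f(p^2-\bar V)\,dp,\qquad\bar V=\int_0^1V(x+v(y-x))\,dv .$$

**Proposition 3.4.** For $x\in\mathcal X$ and $d=|x-y|\le\frac14$, in local units,
$$|f(H_U)(x,y)-f^w(x,y)|\lesssim\hbar^{-3/2}M^{-1/2}+\hbar^{-5/2}d^{3/2}.\tag{3.17}$$
Moreover, Proposition 2.1(i) and (ii) hold.

*Proof.* (a) *Localization.* Extend $V$ from $|y-x|\le\frac12$ to a function on $\mathbb R^3$ that is $\asymp1$ and has bounded derivatives. Call the resulting operator $\tilde H$. Let $\vartheta$ be a cutoff supported in this ball and equal to $1$ on $|y-x|\le\frac13$.

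With $w_y=[\tilde H,\vartheta](\tilde H-z)^{-1}\delta_y$, the two resolvent kernels differ by
$$\int w_y\bigl((H_U-z)^{-1}w_x-\vartheta(\tilde H-z)^{-1}\delta_x\bigr).$$
For $\operatorname{Re}z\le C$ and $|\operatorname{Im}z|\le1$, the Combes–Thomas estimate for $\tilde H$ bounds this by
$$C(\hbar|\operatorname{Im}z|)^{-C}\exp\bigl(-c\hbar^{-1}\bigl(|\operatorname{Im}z|+(-\operatorname{Re}z-C)_+^{1/2}\bigr)\bigr).$$
Use the Helffer–Sjöstrand formula, with an extension of $f$ supported in $|\operatorname{Im}z|\le\epsilon$. It shows that the kernels of $f(H_U)$ and $f(\tilde H)$ differ by $O(\hbar^{-C}(\hbar/\epsilon)^N)$ for every $N$.

This step needs only that $V$ is bounded and $\hbar\le\epsilon\le1$. Take $\epsilon=1$ and use $f(\tilde H)\le Ce^{-\tilde H}$. This gives the density bounds of Proposition 2.1(i) for $|x|\ge h^2$. Here we measure energy in units of $h^2/b^2$ when $b\ge1/h$, and use unit balls for the second projector when $b\ge1$.

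On the range of either projector $\|H_U\phi\|\lesssim h^{-2}\|\phi\|$. Hardy's inequality then gives $\|\Delta\phi\|\lesssim h^{-4}\|\phi\|$, and so $\|\phi\|_\infty^2\lesssim h^{-6}\|\phi\|^2$. This completes (i).

(b) *Short times.* There is a Schwartz function $\varphi$ such that
$$f(E)={\rm const}+{\rm p.v.}\!\int e^{-itE/\hbar}\varphi(Mt)\,\frac{dt}t .$$
Times $|t|\ge c$ contribute $O(h^\infty)$. For shorter times, Theorem A.2 gives the kernel of $e^{-it\tilde H/\hbar}$ as
$$(4\pi i\hbar t)^{-3/2}(1+O(t^2))e^{iS/\hbar},\qquad S=\frac{d^2}{4t}+t\,\Omega(t^2,x,y),$$
where $\Omega$ is smooth and $\Omega(0,x,y)=\bar V$. The kernel $f^w$ is given by the same integral with amplitude $1$ and $\Omega=\bar V$.

Let $d_1=\max(d,\hbar)$. Let $\zeta$ be smooth, with $\zeta=0$ on $[-1,1]$ and $\zeta=1$ outside $[-2,2]$. Substitute
$$\tau=t\bigl(1+\zeta(t/d_1)(\Omega/\bar V-1)\bigr).$$
This is the identity near $t=0$, and both $\tau/t$ and $d\tau/dt$ are $1+O(t^2)$. Moreover
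$$S=\frac{d^2}{4\tau}+\tau\bar V+O\bigl(|t|\min(t^2,d_1^2)\bigr).$$
The two kernels therefore differ by at most
$$C\hbar^{-3/2}\int|t|^{-5/2}\Bigl(t^2+\frac{|t|\min(t^2,d_1^2)}\hbar\Bigr)\frac{dt}{1+M^2t^2}.$$
This proves (3.17). Its diagonal case, for a step and for a bump $f_0$, gives (ii). ∎

From now on $0\le f_0\le1$, with $f_0=1$ on $(-\infty,-2]$ and $f_0=0$ on $[-1,\infty)$. Put $F=1_{(-\infty,0)}-f$. With $N_\ell$ and $I$ taken for the potential $U$, define
$$s_\ell^U=N_\ell-kI(0,\mu_\ell),\qquad\xi_U=2q\sqrt h\sum_{h^{0.6}\le\mu_\ell\le\mu_0}s_\ell^U\mu_\ell\,\varpi_{\mu_\ell}.$$

**Proposition 3.5.** $\|\eta_{P_U}-\kappa u-\xi_U\|_{\mathsf D}\lesssim h^c$.

*Proof.* We must bound the radial measure
$$\mathsf e=\rho_{P_U}-\frac q{6\pi^2}h^{-3}U^{3/2}-h^{-3/2}\xi_U .$$
Let ${\rm Err}(b)$ be the supremum of $|\mathsf e(a)|$ over radial $a$ supported in the layer $b$ with $\|a\|_{H^1(dt)}\le1$. By duality and Hardy's inequality, $\|\mathsf e\|_{\mathsf D}\lesssim\sum_bb^{-1/2}{\rm Err}(b)$. We need this sum to be $O(h^{-3/2+c})$.

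Let $A=b/\sqrt{W(b)}$. The measure $\varpi_\mu$ meets the layer only if $\lambda\lesssim1/\hbar$, and then its mass there is $\lesssim A\omega(\mu)\lesssim\min(1,b^{3/2})$. Hence ${\rm Err}(b)\lesssim\hbar^{-3}+\min(1,b^3)$ always, and ${\rm Err}(b)\lesssim M\hbar^{-2}$ in $\mathcal X$. These bounds suffice unless $h^{1.1}\le b\le h^{-1/4}$. In that range we prove ${\rm Err}(b)\lesssim h^c\hbar^{-3/2}$.

By (3.17), the part $f(H_U)$ causes an error $\hbar^{-3/2}M^{-1/2}$. Return to the energy units of $H_U$, so that $\epsilon=M\hbar W(b)$ and $\epsilon A=Mh$. It remains to prove that
$$\sum_\ell2\lambda\sum_nF(E_n)\langle r^2a\rangle_n=\frac{k^3}{4\pi^2}\int F\,dE\int a\sqrt W\,dx+\sum_{\mu_\ell\ge h^{0.6}}2\lambda s_\ell^U\varpi_{\mu_\ell}(a)+O(\hbar^{-1.49}).\tag{3.18}$$
Indeed, the first term on the right equals $\int aF^w(x,x)\,dx+O(M^2\hbar^{-1})$.

(a) *Reductions.* For $\lambda\ge C/\hbar$ we have $Q\le-\mu^2/2$ near the layer, so these channels are exponentially small.

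Channels whose orbit of energy zero has $w\le\hbar^{0.27}$ matter only if $b\asymp1$. They have total weight $\sum2\lambda\lesssim\hbar^{-1.46}$, and each has $O(M)$ levels in $\operatorname{supp}F$. We discard them. In the other channels $w$ varies by a bounded factor on $\operatorname{supp}F$, and $R\gtrsim b$. The channels with $w\asymp w_1$ have weight $\lesssim\hbar^{-2}w_1^2$.

Mollify $a$ in $t$ at the scale $1/\Xi$, where $\Xi=\hbar^{-0.53}$. The change is $O(\Xi^{-1})$ in $L^2$, and $O(\Xi^{-0.99})$ in $L^p$ for some $p>2$. By Proposition 2.1(ii) and Hölder's inequality, each term of (3.18) changes by $O(M\hbar^{-2}\Xi^{-0.99})$. So we may assume that $|a^{(j)}|\lesssim\Xi^{j-1/2}$ for $j\ge1$.

(b) *Classical averages.* Let $\bar a=[r^2aQ^{-1/2}]/(2T)$, so that $|\bar a|\lesssim A/T$. Solve $\mathcal Lg=r^2(a-\bar a)$. The integral $\mathcal I$ in (3.10) is at most a constant times
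$$AD^{-1/2}1_{r+\mu^2\gtrsim b}+\frac AT\bigl(\mu^2+r+\overline R^2r^2\bigr).$$
So (3.7) and (3.8) give
$$|\langle r^2a\rangle-\bar a|\lesssim\hbar^2\Xi^{5/2}w^{-1}\langle r^21_{r\asymp b}\rangle+\hbar^2w^{-4}\bigl(\min(b,1)/\underline R\bigr)^{3/2}.$$
For $w=1$, the first term sums to $O(M\Xi^{5/2})=O(M\hbar^{-1.33})$, by Proposition 2.1(ii). For the second term use $N_\ell\lesssim k$ and $|E_n|\lesssim1+k^2(n+1)^{-2}$. They give $O(\hbar\max(1,b))=O(\hbar^{2/3})$ per channel. For $w<1$ there are $O(M)$ levels per channel, and the total is again $O(M\hbar^{-1.33})$.

Next freeze the numerator of $\bar a$ at
$$\mathsf a(\mu)=\tfrac12\bigl[r^2a\,(r^2W-\mu^2)^{-1/2}\bigr]=\varpi_\mu(a)/\omega(\mu).$$
This changes $Q$ near the layer by a smooth function of size $M\hbar D$. Differentiate the integral, integrating by parts once near the turning points. The numerator changes by $O(AM\hbar\,\Xi^{1/2}w^{-2})$.

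By (3.12), the good states of one channel satisfy $A\sum_nF(E_n)/T\lesssim M$. So the freezing error totals $O(M^2\hbar^{-1}\Xi^{1/2}|\log h|)$. The other states of a channel satisfy $\sum_nA/T\lesssim Ah^{0.8}\le1$. Hence the channels $\mu<h^{0.6}$ contribute $O(Mh^{-0.8})$. This is $O(h^{-3/2+c}b^{1/2})$, so it is harmless in the sum over $b$, and we allow it as an additional error in (3.18) and in ${\rm Err}(b)$.

(c) *Summation.* We are left with $\sum_\ell2\lambda\,\mathsf a(\mu_\ell)\sum_n\mathcal G(I(E_n,\mu_\ell))$. Here $\mathcal G=F(\mathcal H)\partial_\nu\mathcal H$, and $F$ is continued by $1$ to $E\ge0$. By (3.12) and partial summation,
$$\sum_n\mathcal G(I(E_n,\mu))=k\int_{-\infty}^0F\,dE+\frac{s_\ell^U}{T(0,\mu)}-\int_0^I\partial_\nu\mathcal G\;\mathsf s(k\nu)\,d\nu+O\Bigl(\frac1{\lambda A}\Bigr).$$
The part of $\partial_\nu\mathcal G$ containing $F'$ is a smooth bump on the scale $\epsilon T\gtrsim Mh$. It contributes $O(M^{-\infty})$. In the other part, one integration by parts and (3.4) give $O(\hbar/A)$.

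Since $|\mathsf a|\lesssim A$, these errors total $O(1/\hbar)$. Also $1/T(0,\mu)=\omega(\mu)(1+O(h^{3/2}))$. Finally, the derivative bound of (b) lets us replace $\sum_\ell2\lambda\,\mathsf a(\mu_\ell)$ by
$$2k^2\int\mu\,\mathsf a(\mu)\,d\mu=\frac{k^2}{4\pi^2}\int a\sqrt W\,dx .$$
This proves (3.18), up to the harmless error noted in (b). ∎

We also need a pointwise bound for $\xi_U$. By Newton's theorem, a radial measure satisfies
$$\|f\|_{\mathsf D}^2=\int_0^\infty f(\{|x|\le r\})^2\,r^{-2}dr .\tag{3.19}$$
The weights $g_r(\mu)=\mu\,\varpi_\mu(\{|x|\le r\})$ obey
$$\|g_r\|_{BV(\mu\asymp\mu_1)}\lesssim\mu_1\min(1,r^2).\tag{3.20}$$

To see this, define an increasing variable $v(t)$ by $\Lambda=\mu_0^2/(1+v^2)$. Put $v=v_0\sin\phi$, where $v_0^2=\mu_0^2/\mu^2-1$. Then $\varpi_\mu$ is proportional to $j(v_0\sin\phi)\,d\phi$, with $j=r^2\sqrt{1+v^2}/v'\asymp r^2$ and $|dj/dv|\lesssim j/(1+|v|)$. So the differential of $\varpi_\mu(\{|x|\le r\})$ in $\mu$ is bounded by
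$$C\min(1,r^2)\Bigl(\frac{|dv_0|}{1+v_0}+\Bigl|d\arcsin\frac{v}{v_0}\Bigr|\Bigr).$$
This gives (3.20). Now (3.6), (3.13), (3.19) and (3.20) yield
$$\|\xi\|_{\mathsf D}+\|\xi_U\|_{\mathsf D}\lesssim h^{-1/6}.\tag{3.21}$$

### 3.4. Dirac term

*Proof of Proposition 2.1(iii) and (v).* Fix $x\in\mathcal X$ and work in local units, with $d=|x-y|$. Let $K(d,V)$ be the Fermi projector kernel for the constant potential $V$. Then
$$|K|\lesssim\frac{1}{\hbar(\hbar+d)^{2}},\qquad\partial_VK=\frac{\sin(d\sqrt V/\hbar)}{4\pi^2\hbar^2d}.$$
Put $K_0=K(d,V(x))$, $\bar K=K(d,\bar V)=K_0+O(\hbar^{-2})$ and $k_F=\sqrt{V(x)}/\hbar$. For $d\le d_1=\hbar^{0.45}$, Proposition 3.4 gives
$$P_U(x,y)=\bar K+Y+O(\hbar^{-1.83}),\qquad Y=F(H_U)(x,y)-F^w(x,y).$$
Here $|Y|\lesssim M\hbar^{-2}$ and $\int Y^2dy\lesssim M^2\hbar^{-2}$. Splitting at $d=\hbar^{2/3}$, we get
$$\int|K_0Y|\,dy\lesssim M\hbar^{-7/3},\qquad \int Y^2d^{-1}dy\lesssim M^2\hbar^{-8/3}.$$

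It follows that $\int_{d\le\sqrt\hbar}P_U^2\,dy\ge K_0(0)-C\hbar^{-5/2}$. On the other hand $\int P_U^2\,dy=P_U(x,x)=K_0(0)+O(M\hbar^{-2})$. Hence
$$\int_{d\ge\sqrt\hbar}P_U(x,y)^2dy\lesssim\hbar^{-5/2}.$$
Together with the decomposition above, this proves (iii).

Consider $X(x)=\int P_U(x,y)^2d^{-1}dy$. The range $d\ge d_1$ contributes $O(\hbar^{-2.95})$. Up to the same error, the range $d\le d_1$ contributes $\int(\bar K^2+2\bar KY)d^{-1}dy$.

In the first term substitute $d\sqrt{\bar V}/\hbar$ for $d$ on each ray. The correction linear in $d$ is odd in the direction of the ray and cancels. We get $k_F^4/(4\pi^3)+O(\hbar^{-2}d_1^{-2})$.

In the second term, $d\ge\hbar^{0.6}$ contributes $O(M\hbar^{-2.9})$ by Cauchy–Schwarz. For smaller $d$, replace $\bar K$ by $K_0$ at a cost $O(M\hbar^{-2.8})$. Then only the spherical mean of $Y$ about $x$ matters. We have
$$(-\hbar^2\Delta_y-V(x))F(H_U)(x,y)=O\bigl((\epsilon+d)M\hbar^{-2}\bigr),$$
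and $F^w$ is explicit. Solving the radial Helmholtz equation shows that this mean is
$$Y(x)\frac{\sin k_Fd}{k_Fd}+O\bigl(M\hbar^{-3}(\epsilon+d)^2\bigr).$$
Therefore, with an absolute constant $C_1$,
$$X(x)=\frac{k_F^4}{4\pi^3}+C_1k_F\bigl(P_U(x,x)-K_0(0)\bigr)+O(\hbar^{-2.95}).$$

Integrate this against a smooth cutoff to $\mathcal X$ and multiply by $-qh^3/2$. The first term gives $\mathsf{Dirac}+O(h^{1/2})$. The remainder gives $\sum_be_b\hbar^{0.05}\lesssim h^c$. The cut-off function $\sqrt U$ has $\dot H^1$ norm $O(|\log h|^{1/2})$. So the middle term gives $O(h^2|\log h|^{1/2}h^{-5/3})$, by Proposition 3.5 and (3.21).

Finally, $X(x)$ is always bounded by a constant times the $4/3$ power of the density bound in (i). This follows by splitting the integral and using $P_U(x,y)^2\le P_U(x,x)P_U(y,y)$. It handles the complement of $\mathcal X$ and the last assertion of (v). ∎

### 3.5. Averaging over $Z$

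We say that $f(Z)\to0$ *in the mean* if $X^{-1}\sum_{Z\le X}|f(Z)|\to0$. Convergence *in the mean square* is defined similarly. The arguments here follow those for lattice point remainders in [HB, Bl, CFS].

Periodic orbits are labelled by the integers $m\ge1$ and $n$ with $\frac32<\frac nm\le\varkappa$. Define
$$I'(\mu_{mn})=-\frac nm,\qquad A_{mn}=mI(\mu_{mn})+n\mu_{mn},\qquad\alpha_{mn}=\frac{(-1)^{m+n}}{\pi m^{3/2}|I''(\mu_{mn})|^{1/2}},\tag{3.22}$$
where $\alpha_{mn}$ is halved if $n/m=\varkappa$. Put
$$\xi^N=2q\sum_{m\le N}\sum_n\alpha_{mn}\mu_{mn}\varpi_{\mu_{mn}}\sin\bigl(2\pi kA_{mn}-\tfrac\pi4\bigr).$$

**Proposition 3.6.**

(i) $\limsup_{X\to\infty}X^{-1}\sum_{Z\le X}\|\xi-\xi^N\|_{\mathsf D}^2\lesssim N^{-1/3}$.

(ii) For each $u\in\mathcal U$, $\|\xi_U-\xi\|_{\mathsf D}\to0$ in the mean square.

(iii) $X^{-1}\sum_{Z\le X}\mathsf{Shell}_1\to0$.

*Proof.* (a) Let $g$ be absolutely continuous, with $\|g\|_{BV(\mu\asymp\mu_1)}\le\mu_1$ for all $\mu_1$. Put
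$$S_\theta=k^{-1/2}\sum_\ell g(\mu_\ell)\,\mathsf s(kI(\mu_\ell)+\theta),\qquad S^N=\sum_{m\le N}\sum_n\alpha_{mn}g(\mu_{mn})\sin\bigl(2\pi kA_{mn}-\tfrac\pi4\bigr).$$
Let $\mathsf A$ be the average over $k\in[K,(1+\varepsilon)K]$. We claim that $\mathsf A|S_\theta|^2\le C_\varepsilon$, and that
$$\limsup_{K\to\infty,\ \theta\to0}\mathsf A|S_\theta-S^N|^2\le CN^{-1/3}.\tag{3.23}$$

Expand $\mathsf s(x)=\sum_m(-1)^m\sin(2\pi mx)/(\pi m)$.

*The harmonics $m>K^{1.1}$.* Since $J\asymp1$, they contribute $O(K^{1/2}K^{-0.55})$ in $L^2(\mathsf A)$. The channels $\mu\le K^{-1/2}$ contribute $o(1)$ trivially.

*Fixed $m$.* By Theorem A.3(ii), the contribution is bounded by $C_m$ times the sum of the dyadic $BV$ norms of $g$. So we may take $g$ smooth and zero near $0$. Poisson summation and stationary phase then give the $m$-th term of $S^N$, up to $o(1)$.

*The harmonics $N<m\le K^{1.1}$.* Apply Theorem A.3(ii) and partial summation on each block $\mu\asymp\mu_1$. The hypotheses hold by (3.5), with $L=k\mu_1$ and $F=mk\mu_1^{1+\sigma}$. The errors sum to $O(N^{-1/2}+K^{-1/2}\log^2K)$. The main terms with $m\asymp m_1$ form a trigonometric sum with $O(m_1^2)$ frequencies $A_{mn}$ and coefficients $O(\mu_1m_1^{-3/2})$.

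We count these frequencies in an interval of length $1/(\varepsilon K)$. As a function of real $(m,n)$, $A$ has gradient $(I,\mu)$. With $j=n-m$, a level curve of $A$ is a graph $m=\phi(j)$, and
$$\phi'=-\frac\mu{I+\mu},\qquad |\phi''|\asymp\frac1{m_1|I''|}\gtrsim\frac{\mu_1}{m_1}.$$
By Theorem A.3(i), the count is $\lesssim m_1/(\varepsilon K)+m_1^{2/3}\mu_1^{-1/3}$. By Theorem A.3(iii), the block has mean square
$$\lesssim\mu_1^2\bigl((\varepsilon K)^{-1}+(m_1\mu_1)^{-1/3}\bigr).$$
Summing the square roots over dyadic $m_1$ and $\mu_1$ proves (3.23). The same estimates with $N=0$ give the uniform bound.

The function $|S_\theta-S^N|^2$ has total variation $O_N(K^2)$ on the interval, and the interval contains $\asymp\varepsilon K^3$ integers $Z$. So the same bounds hold for averages over integers. Now (3.19), (3.20) and dominated convergence give (i).

(b) For the potential $U$,
$$kI(0,\mu)=kI(\mu)+k^{-1/2}\phi(\mu)+O(k^{-2}),\qquad \phi(\mu)=\varpi_\mu(u)/\omega(\mu),$$
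and $\phi$ is continuous on $[0,\mu_0]$. The channels $\mu\le h^{0.3}$ and the last channel are negligible. In the others, the error in (3.13) is $o(k^{-1/2})$.

Take a finite smooth partition of unity in $\mu$, with $|\phi-\phi_i|\le\varepsilon$ on the $i$-th piece. On that piece, with $\theta_\pm=K^{-1/2}(\phi_i\pm C\varepsilon)$, monotonicity of the integer part gives
$$\mathsf s(kI(\mu_\ell)+\theta_-)-2C\varepsilon K^{-1/2}\le s_\ell^U\le\mathsf s(kI(\mu_\ell)+\theta_+)+2C\varepsilon K^{-1/2}.$$
The weights $g_r$ are nonnegative. By (3.23), $S_{\theta_\pm}-S_0\to0$ in the mean square. So the limiting mean square of $\|\xi_U-\xi\|_{\mathsf D}$ is $O(\varepsilon^2)$, and $\varepsilon$ is arbitrary.

(c) Let $g=2\mu\omega/J$. The function $G(k)=\sum_\ell g(\mu_\ell)\mathsf b_3(s_\ell)$ is continuous in $k$, and
$$-\frac{dG}{dk}=\sum_\ell\mu_\ell\,\omega(\mu_\ell)\bigl(s_\ell^2-\tfrac1{12}\bigr)+k^{-1}\sum_\ell\mu_\ell\, g'(\mu_\ell)\,\mathsf b_3(s_\ell).$$
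By (3.6), $G=O(k^{2/3})$ and the last term is $O(k^{-1/3})$. So the sum in (1.2) has mean zero over real $Z$. The terms containing $s_*$ are periodic in $k$ with mean zero. We pass to integer $Z$ as in (a). ∎

## 4. Main theorems

Let $c_7,c_6,c_5$ be the constants in (1.1), and let $\mathsf{Shell}_1$ and $\mathsf{Shell}_2$ be given by (1.2) and (1.3).

**Theorem 4.1.** We have
$$\mathsf E(Z)=c_7Z^{7/3}+c_6Z^2+c_5Z^{5/3}+Z^{4/3}\bigl(\mathsf{Shell}_1+\mathsf{Shell}_2+\mathsf r(Z)\bigr),\tag{4.1}$$
where
$$\lim_{X\to\infty}\frac1X\sum_{Z\le X}|\mathsf r(Z)|=0.$$
In particular $\mathsf r(Z)\to0$ along a set of integers of density one. For every $Z$,
$$-CZ^{-c}\le\mathsf{Shell}_2+\mathsf r(Z)\le CZ^{1/9}.\tag{4.2}$$

For each value $A$ taken by the actions (3.22), define the finite sum
$$\xi_A=2q\sum_{A_{mn}=A}\alpha_{mn}\mu_{mn}\varpi_{\mu_{mn}} .$$

**Theorem 4.2.** The averaged energy has a term of order $Z^{4/3}$:
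$$\lim_{X\to\infty}\frac1X\sum_{Z\le X}\frac{\mathsf E(Z)-c_7Z^{7/3}-c_6Z^2-c_5Z^{5/3}}{Z^{4/3}}=c_4:=\frac12\sum_A\mathcal Q(\xi_A),\qquad0<c_4<\infty .$$

Let $\mathcal Sf=f-4\pi\kappa(-\Delta+4\pi\kappa)^{-1}f$ be the charge $f$ after Thomas–Fermi screening.

**Theorem 4.3.** For any choice of ground states, with density matrices $\gamma$, we have $\|\eta_\gamma-\mathcal S\xi\|_{\mathsf D}\to0$ in the mean square. In the original variables, with $\rho_Z^{\rm TF}(x)=Z^2\rho^{\rm TF}(Z^{1/3}x)$,
$$\lim_{X\to\infty}\frac1X\sum_{Z\le X}Z^{-4/3}\|\rho_\Psi-\rho_Z^{\rm TF}\|_{\mathsf D}^2=\frac12\sum_A\|\mathcal S\xi_A\|_{\mathsf D}^2\in(0,\infty).$$

*Proof of Theorems 4.1–4.3.* (a) *Bounds for every $Z$.* Use Propositions 2.2 and 2.3 with $u=0$, and Proposition 3.5. They give
$$-Ch^c\le Z^{-4/3}\mathsf E-\mathcal E_0\lesssim1+\|\xi_W\|_{\mathsf D}^2,\qquad \mathsf T(\gamma)\lesssim1+\|\xi_W\|_{\mathsf D}^2 .$$
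With (3.21) and Proposition 3.3, this proves (4.2) for some three leading coefficients. They are those of (1.1), because $\mathsf{Shell}_1=O(k^{2/3})$ by (3.6). Also $h^c\mathsf T(\gamma)\to0$ in the mean, by Proposition 3.6.

(b) *Linear response.* Fix $u\in\mathcal U$. Below, $o(1)$ is understood in the mean. By Propositions 3.5 and 3.6(ii),
$$\|\eta_{P_U}-\xi-\kappa u\|_{\mathsf D}^2=o(1).\tag{4.3}$$
The function
$$\tau\mapsto\min_{0\le\gamma\le1}\bigl(\mathsf T(\gamma)-\tau\langle\eta_\gamma,u\rangle\bigr)$$
is concave and vanishes at $0$. The minimum is attained at the projector $P_\tau$ for the potential $W+\tau h^{3/2}u$. The derivative is $-\langle\eta_{P_\tau},u\rangle$ almost everywhere, and it is monotone. Bound its integral above and below by Riemann sums, and apply (4.3) at the nodes. This gives
$$\min_\gamma\bigl(\mathsf T(\gamma)-\langle\eta_\gamma,u\rangle\bigr)=-\langle\xi,u\rangle-\frac12\int\kappa u^2+o(1),\qquad\mathsf T(P_U)=\frac12\int\kappa u^2+o(1).$$

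We also have the identity
$$\langle\eta,u\rangle+\frac12\|\eta\|_{\mathsf D}^2=\frac12\Bigl\|\eta-\frac{\Delta u}{4\pi}\Bigr\|_{\mathsf D}^2-\frac{\|\nabla u\|^2}{8\pi}.$$
Propositions 2.2 and 2.3 now give
$$\mathcal F^-(u)+\frac12\Bigl\|\eta_\gamma-\frac{\Delta u}{4\pi}\Bigr\|_{\mathsf D}^2-o(1)\le Z^{-4/3}\mathsf E-\mathcal E_0\le\mathcal F^+(u)+o(1),\tag{4.4}$$
$$\mathcal F^-(u)=-\langle\xi,u\rangle-\frac12\int\kappa u^2-\frac{\|\nabla u\|^2}{8\pi},\qquad\mathcal F^+(u)=\frac12\int\kappa u^2+\frac12\|\xi+\kappa u\|_{\mathsf D}^2 .$$

(c) *Optimization.* Since $\kappa\lesssim|x|^{-2}$, both functionals are continuous on $\dot H^1$. Both are stationary at
$$u_*=-4\pi(-\Delta+4\pi\kappa)^{-1}\xi,$$
with the common value $\mathcal Q(\xi)$. Hence $\mathcal F^\pm(u)=\mathcal Q(\xi)+O(\|\nabla(u-u_*)\|^2)$. Also $\Delta u_*/(4\pi)=\mathcal S\xi$.

For fixed $N$, the measure $\xi^N$ stays in a bounded subset of a finite-dimensional space. Use Proposition 3.6(i) and the density of $\mathcal U$. For any $\varepsilon>0$ we can then choose $u(Z)$ from a fixed finite subset of $\mathcal U$, so that the limiting mean of $\|\nabla(u(Z)-u_*)\|^2$ is at most $\varepsilon$. As the subset is finite, (4.4) holds with $u=u(Z)$. Letting $\varepsilon\to0$ proves (4.1) and the first assertion of Theorem 4.3.

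(d) *The mean values.* The functions $\sin(2\pi Z^{1/3}A-\frac\pi4)$ for distinct $A>0$ are orthogonal in the mean, and each has mean square $\frac12$. So Proposition 3.6(i) shows that $\sum_A\|\xi_A\|_{\mathsf D}^2<\infty$. It also shows that $\mathcal Q(\xi)$ and $\|\mathcal S\xi\|_{\mathsf D}^2$ have the stated means. The mean of $\mathsf{Shell}_1$ vanishes by Proposition 3.6(iii).

Finally, $\varkappa>\frac32$ by (3.5), so there are periodic orbits. Since $A_{mn}=mJ(\mu_{mn})$, distinct pairs with the same action have distinct $\mu_{mn}$. The measures $\varpi_\mu$ have strictly nested supports, so they are linearly independent. Thus every $\xi_A\ne0$. As $\mathcal Q$ is positive definite and $\mathcal S$ is injective, both limits are positive. ∎

**Remark 4.4.**

(i) Multiplied by $Z^{4/3}$, the sum in (1.2) is the sum of order $Z^{3/2}$ studied in [CFS]. The cubic term in (1.2) is that of Englert and Schwinger. For $q=2$, the Thomas–Fermi data in [E] give its coefficient as $0.3206$ Hartree, which agrees with [E, (9.4)].

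(ii) Theorems 4.1 and 4.2 also hold for the Hartree–Fock energy, which lies between $\mathsf E(Z)$ and the upper bound of Proposition 2.3.

(iii) We do not prove that $\mathsf r(Z)\to0$ along all integers. The measure $\xi$ is a normalized lattice point remainder, and its pointwise size is a question of the same type as the Gauss circle problem.

## Appendix: Results used

**Theorem A.1** (Fefferman–Seco [FS2]; the proof is computer-assisted). There is $c>0$ such that $I''\le-c$ on $(0,\mu_0)$.

**Theorem A.2** (Fujiwara [F]). Let $V$ be smooth on $\mathbb R^3$ with bounded derivatives. For $0<|t|\le t_0$, the kernel of $\exp(-it(-\hbar^2\Delta-V)/\hbar)$ is $(4\pi i\hbar t)^{-3/2}a\,e^{iS/\hbar}$. Here $S$ is the classical action, and $|a-1|\le Ct^2$ uniformly in $x$, $y$ and $0<\hbar\le1$.

The product $tS$ is the critical value of $\int_0^1(\frac14|\dot x|^2+t^2V(x))$. This gives the form of $S$ used in Proposition 3.4.

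**Theorem A.3** (van der Corput; see [GK, Mo]). Write $e(x)=e^{2\pi ix}$.

(i) Let $|\phi'|\le C$ and $|\phi''|\ge\epsilon$ on an interval of length at most $L$, where $L\ge1$ and $\epsilon\le C/L$. Then the number of integers $j$ in the interval with $\phi(j)$ in a given arc of $\mathbb R/\mathbb Z$ differs from its equidistributed value by $O((L/\epsilon)^{1/3})$. This follows from the second derivative test and the Erdős–Turán inequality.

(ii) On an interval contained in $[L,2L]$, let $-\phi''\asymp FL^{-2}$ and $|\phi^{(j)}|\lesssim FL^{-j}$ for $j=3,4$. Then
$$\sum_je(\phi(j))=\sum_{\phi'(x_n)=n\in\mathbb Z}\frac{e(\phi(x_n)-nx_n-\frac18)}{|\phi''(x_n)|^{1/2}}+O\bigl(\log(2+F/L)+LF^{-1/2}\bigr).$$

(iii) Suppose that every interval of length $1/L$ contains at most $N$ of the numbers $A_j$. Then the mean of $|\sum_j c_je(kA_j)|^2$ over any $k$-interval of length $L$ is $\lesssim N\sum_j|c_j|^2$.

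**Theorem A.4.**

(i) (Fefferman–de la Llave [FL].) If $\chi_{z,r}$ is the indicator of the ball with centre $z$ and radius $r$, then
$$\frac1{|x-y|}=\frac1\pi\int_0^\infty\!\!\int\chi_{z,r}(x)\chi_{z,r}(y)\frac{dz\,dr}{r^5}.\tag{A.1}$$

(ii) (Lieb–Thirring [LT].) For $0\le\gamma\le1$, $\int\rho_\gamma^{5/3}\le C\operatorname{Tr}(-\Delta)\gamma$.

(iii) (Lieb [L].) If $0\le\gamma\le1$ and $\operatorname{Tr}\gamma\le Z$, then $\mathsf E(Z)$ is at most the Hartree–Fock functional of $\gamma$.

(iv) (Calogero [C].) For nonincreasing $U\ge0$, the Dirichlet operator $-h^2\partial_r^2-U$ on the half-line has at most $\frac2{\pi h}\int\sqrt U\,dr$ negative eigenvalues.
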